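# A CAT(0) group with continuum many asymptotic cones

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit compact nonpositively curved square complex whose fundamental group has at least continuum many pairwise non-homeomorphic asymptotic cones. No set-theoretic hypothesis is used. This solves two problems on Sapir's 2007 list, one of them going back to Gromov. We deduce that one CAT(0) group has the largest possible number of asymptotic cones in every model of ZFC. We also obtain a finitely presented group whose cones realize the largest possible number of fundamental groups.

## 1. Introduction

For a nonprincipal ultrafilter $\omega$ on $\mathbb N$, the asymptotic cone $\operatorname{Con}_\omega(M)$ of a metric space $M$ is the ultralimit of the pointed spaces $(M,d/n)$. As in [KSTT], we count cones using this scaling sequence. Our lower bounds hold a fortiori if other scaling sequences are allowed. Write $\mathfrak c=2^{\aleph_0}$.

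Gromov [G] asked how the cones of a finitely generated, or finitely presented, group can depend on $\omega$. The best previous results are these.

* Thomas and Veličković [TV] found a finitely generated group with two non-homeomorphic cones. Druţu and Sapir [DS] found one whose cones have $\mathfrak c$ different fundamental groups. Neither group is finitely presented.
* Kramer, Shelah, Tent and Thomas [KSTT] proved that a uniform lattice in $\mathrm{SL}_3(\mathbb R)$ has $2^{\mathfrak c}$ cones up to homeomorphism if the Continuum Hypothesis (CH) fails, but only one if CH holds. They also proved that under CH every finitely generated group has at most $\mathfrak c$ cones up to isometry.
* In ZFC, Olshanskii and Sapir [OS] found a finitely presented group with both a simply connected and a non-simply connected cone. Osin and Ould Houcine [OO] found one with a countably infinite family of non-homeomorphic cones.

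Sapir asks whether, under CH, a finitely presented group can have continuum many cones [S, Problem 2.1]. He says that this problem can probably be attributed to Gromov, and suggests looking for an example whose cones have different fundamental groups. In the same setting he asks whether a CAT(0) group can have more than one cone [S, Problem 2.2]. We answer all of these questions affirmatively.

Let $G$ be the group with the 14 generators $a_x,b_x$, where $x\in\{0,3,6,9,12,5,10\}\subset\mathbb Z/15$, and the 33 relations
$$a_x\,b_{x-y}=b_y\,a_{x+y}\qquad(x,y\text{ both multiples of }3\text{, or both multiples of }5).$$
For a prime $p$, let $L_p(\omega)$ be the set of finite positive limits $\lim_\omega p^{e_n}/n$ with $e_n\in\mathbb N$. This set is a single coset of $p^{\mathbb Z}$ in the multiplicative group $\mathbb R_{>0}$. Put
$$\theta(\omega)=L_5(\omega)/L_3(\omega)\in\mathbb R_{>0}/3^{\mathbb Z}5^{\mathbb Z}.$$

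**Theorem A.** *The group $G$ is the fundamental group of a compact nonpositively curved square complex. If $\operatorname{Con}_\omega(G)$ and $\operatorname{Con}_{\omega'}(G)$ are homeomorphic, then $\theta(\omega)=\theta(\omega')$. Every value of $\theta$ occurs. Hence $G$ has at least $\mathfrak c$ pairwise non-homeomorphic asymptotic cones.*

Let $\mathfrak m=\mathfrak c$ if CH holds and $\mathfrak m=2^{\mathfrak c}$ otherwise. No finitely generated group has more than $\mathfrak m$ cones, by [KSTT] and because there are $2^{\mathfrak c}$ ultrafilters. Fix a torsion-free uniform lattice $\Lambda<\mathrm{SL}_3(\mathbb R)$ and a lattice $\Sigma$ in the three-dimensional Lie group Sol.

**Theorem B.** *The CAT(0) group $G*\Lambda$ has exactly $\mathfrak m$ asymptotic cones up to homeomorphism.*

**Theorem C.** *The asymptotic cones of the finitely presented group $G*\Lambda*\Sigma$ have exactly $\mathfrak m$ fundamental groups up to isomorphism.*

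**Idea of the proof.** The group $G$ is an amalgam over $\mathbb Z^2$ of two lattices in products of trees, one built in characteristic 3 and the other in characteristic 5. The flats along which they are glued can be recognized in the topology of the cone. In characteristic $p$, the Frobenius map produces squares of side $p^e$ whose sides lie in four different gluing flats. We show that in the cone there are no other rectangles of this kind. So the topology detects the two sets of lengths $L_3$ and $L_5$, and therefore their ratio.

**Sources of ideas.** The two lattices come from linear bireversible automata of the kind studied in [BDR, SS]; see also [CV1, CV2]. Frobenius relations in quaternionic lattices appear in [BB]. Section 3 uses the Mason–Stothers logarithmic derivative argument. Section 4 follows the strategy of Kapovich and Leeb [KaL]. Section 8 adapts Eda's idea [E1, E2] of recovering a space from its fundamental group when there are small essential loops everywhere.

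Statements about sequences are meant for $\omega$-almost all $n$, and $x_n=o(n)$ means $\lim_\omega x_n/n=0$.

## 2. The square complex

### Blocks and seams

Let $p$ be an odd prime. Let $K_p$ be the complex with one vertex, oriented *horizontal* edges $a_x$ and oriented *vertical* edges $b_y$, for $x,y\in\mathbb F_p$. For each pair $(x,y)$ it has a square with bottom $a_x$, left side $b_y$, top $a_{x+y}$ and right side $b_{x-y}$. Put $\Gamma_p=\pi_1K_p$.

Any two of the linear forms $x,y,x+y,x-y$ are independent. So the link of the vertex is the complete bipartite graph on the horizontal and vertical half-edges. Consequently the universal cover $\widetilde K_p$ is a product of a horizontal and a vertical $2p$-regular tree [BM]. We identify its vertex set with $\Gamma_p$.

The square indexed by $(0,0)$ is a torus. Glue $K_3$ to $K_5$ along these tori, matching $a_0$ and $b_0$, and call the result $K$. Then $\pi_1K=G$. The link in $K$ is a simple bipartite graph, so the universal cover $X$ of $K$ is CAT(0). The links of $K_3$, $K_5$ and the torus are induced subgraphs, so these subcomplexes are locally convex. See [BH] for these standard criteria.

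A *block of type $p$* is a component of the preimage of $K_p$ in $X$. It is a convex copy of $\widetilde K_p$. A *seam* is a component of the preimage of the torus. Inside a block, a seam has vertex set $g\langle a_0,b_0\rangle$ and is a product $\ell\times m$ of lines in the two trees.

Blocks and seams are the vertices and edges of the Bass–Serre tree of $G=\Gamma_3*_{\mathbb Z^2}\Gamma_5$. Two distinct blocks meet only if they are adjacent, and then they meet in a seam. Each seam $F$ divides $X$ into two closed sides, which are unions of blocks and intersect in $F$.

### Labels

In the field $\mathbb F_p(t)$ put
$$\xi=t,\qquad \eta=\frac{t+1}{2t+1}.$$
The zeros and poles of $\xi$ and $\eta$ are the four distinct points $0,\infty,-1,-1/2$.

The *degree* of a rational function is its number of poles on $\mathbb P^1(\overline{\mathbb F}_p)$, counted with multiplicity. Degree is subadditive under sums and products and is invariant under inversion. We have $\deg(\xi^i\eta^j)=|i|+|j|$. Also
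$$(2t+1)\,\mathbb F_p[\xi^{\pm1}]\ \cap\ \mathbb F_p[\eta^{\pm1}]=\{0\}.\tag{2.1}$$
Indeed, a function in both sets has no poles, so it is constant, and it vanishes at $-1/2$.

Let $g\in\Gamma_p$ act on $\mathbb F_p(t)$ by $z\mapsto\mu(g)z+\lambda(g)$, where
$$\mu(a_x)=\xi,\quad\lambda(a_x)=x(2t+1),\qquad\mu(b_y)=\eta,\quad\lambda(b_y)=-y.$$
This defines an action, since $a_xb_{x-y}$ and $b_ya_{x+y}$ both act by $z\mapsto \xi\eta z+x(t+1)+yt$. Thus $\mu$ is a homomorphism and
$$\lambda(gs)=\lambda(g)+\mu(g)\lambda(s).\tag{2.2}$$
If $s$ has word length $r$, then $\mu(s)$ and $\lambda(s)$ have poles only at the four points above, each of order at most $r$. Hence
$$\deg\mu(s)\le 4r,\qquad \deg\lambda(s)\le4r.\tag{2.3}$$

Call $\lambda(g)$ the *label* of the vertex $g$. The endpoints of an edge have the same label exactly when the edge is a lift of $a_0$ or $b_0$. In particular each seam $F\subset\widetilde K_p$ has a label $\lambda(F)$.

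**Lemma 2.1.** *If two seams $\ell\times m$ and $\ell'\times m'$ of $\widetilde K_p$ have the same label, then $\ell\times m'$ is a seam.*

*Proof.* Let $g$ be a vertex of $\ell\times m'$. There are a vertical word $v$ with $gv\in\ell\times m$ and a horizontal word $h$ with $gh\in\ell'\times m'$. By (2.2), $\lambda(h)=\lambda(v)$. By (2.1), both are zero. So every vertex of $\ell\times m'$ has the label of the two given seams. All edges of this plane are therefore lifts of $a_0$ or $b_0$, and it is a seam. ∎

**Lemma 2.2.** *For every power $q$ of $p$, the following relation holds in $\Gamma_p$:*
$$(b_1\,b_0^{\,q-1}\,b_{-1})\;a_0^{\,q}=a_0^{\,q}\;(b_{-1}\,b_0^{\,q-1}\,b_2).$$

*Proof.* Use the defining relations to rewrite the left side as $a_{x_0}\cdots a_{x_{q-1}}b_{y_0}\cdots b_{y_q}$. Comparing labels gives
$$\eta^q-1=(2t+1)\sum_i x_i\xi^i-\xi^q\sum_j y_j\eta^j.$$
Raising the identity $\eta-1=\xi(1-2\eta)$ to the power $q$ gives $\eta^q-1=\xi^q(1-2\eta^q)$. Therefore
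$$(2t+1)\,\xi^{-q}\sum_i x_i\xi^i=1-2\eta^q+\sum_jy_j\eta^j.$$
By (2.1) both sides vanish. So all $x_i$ are zero and $(y_0,\dots,y_q)=(-1,0,\dots,0,2)$. ∎

## 3. An equation in $\mathbb F_p(t)$

The next lemma gives a converse to Lemma 2.2 that tolerates errors at the corners of a rectangle.

**Lemma 3.1.** *Let $U,V\in\mathbb F_p(t)$ have degree one, with their zeros and poles at four distinct points. Let $A_1,\dots,A_4\in\mathbb F_p(t)$ be nonzero and of degree at most $\delta$. Suppose that $m,k>2\delta$ are integers and*
$$A_1+A_2U^m+A_3U^mV^k+A_4V^k=0.$$
*Then $|m-k|\le8\delta$, and $|m-q|\le10\delta$ for some power $q$ of $p$.*

*Proof.* Put $R=-(A_4/A_1)V^k$. Its order at the zero of $V$ lies between $k-2\delta>0$ and $k+2\delta$. In particular $R$ is nonconstant. Write $R=S^q$, where $q$ is a power of $p$, possibly 1, and $S$ is not a $p$th power. Then $dS\ne0$. Since $q$ divides the order just mentioned,
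$$q\le k+2\delta.\tag{3.1}$$

Let $o$ be the zero of $U$. The equation gives
$$(S-1)^q=R-1=U^m(A_2+A_3V^k)/A_1.$$
So $S-1$ vanishes at $o$ to order at least $(m-2\delta)/q>0$. The nonzero differential $dS/S$ is thus regular at $o$, with order at least $(m-2\delta)/q-1$.

The poles of $dS/S$ are simple and occur among the zeros and poles of $S$. Apart from the zero and the pole of $V$, each such point is a zero or pole of $A_4/A_1$ of multiplicity at least $q$. So $dS/S$ has at most $2+4\delta/q$ poles. A nonzero differential on $\mathbb P^1$ has two more poles than zeros. Hence $(m-2\delta)/q-1\le4\delta/q$, that is,
$$m\le q+6\delta.\tag{3.2}$$

By (3.1) and (3.2), $m\le k+8\delta$. By symmetry, $k\le m+8\delta$. Thus $m-6\delta\le q\le m+10\delta$. ∎

## 4. Recognizing blocks and seams in the cone

Let $C=\operatorname{Con}_\omega(X)$. It is bilipschitz homeomorphic to $\operatorname{Con}_\omega(G)$.

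A *block of $C$* is a nonempty ultralimit $B=\lim_\omega B_n$ of blocks of $X$. A *seam of $B$* is a nonempty ultralimit of seams $F_n\subset B_n$. Blocks and seams are closed in $C$.

A block is a product $T\times T'$ of asymptotic cones of regular trees. Each seam is a product of two lines, hence a Euclidean plane. At every point of $T$ or $T'$ there are $\mathfrak c$ rays issuing in different directions [DP]. In particular, no nonempty open subset of either tree is separable.

For a seam $F=\lim_\omega F_n$, the two sides of $F_n$ have closed ultralimits $C^+$ and $C^-$, the *sides* of $F$. Their union is $C$. Their intersection is $F$, because a geodesic between the two sides of $F_n$ meets $F_n$.

If $B_n\ne B_n'$, then some seam of $B_n$ has $B_n$ on one side and $B'_n$ on the other. So the intersection of the two limits, if nonempty, lies in a seam of $B$. In particular, a block of $C$ determines its defining sequence almost surely, and has a type $p\in\{3,5\}$. We record:

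$(*)$ *If distinct blocks $B,B'$ of $C$ meet, then $B\cap B'$ lies in a seam of $B$.*

Conversely, each seam is the intersection of a block of type 3 and a block of type 5, and is a seam of both.

**Lemma 4.1.** *The complement of a closed separable subset $Z$ of a block $T\times T'$ is path-connected.*

*Proof.* Two points outside $Z$ have path-connected open neighbourhoods $U\times U'$ and $V\times V'$ missing $Z$. The projections of $Z$ to the two trees are separable. So we can choose $y\in U'$ and $x\in V$ outside these projections. The set $(T\times\{y\})\cup(\{x\}\times T')$ is path-connected, misses $Z$, and meets both neighbourhoods. ∎

**Lemma 4.2.** *If $S\subset C$ is homeomorphic to a block of some cone of $X$, then $S$ lies in a block of $C$.*

*Proof.* For every seam $F$, the set $S\setminus F$ is connected by Lemma 4.1. So $S$ lies in one side of $F$.

We first show that any finite set $\{x^1,\dots,x^k\}\subset S$ lies in a block. Choose representing sequences $(x^i_n)$. Let $r_n$ be the least number such that some block of $X$ is within distance $r_n$ of all the $x_n^i$. It suffices to prove that $r_n=o(n)$.

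Suppose not. For each $i$, the blocks meeting the closed ball of radius $r_n/2$ about $x^i_n$ form a subtree of the Bass–Serre tree. These subtrees have no common vertex. By the Helly property of trees, two of them are disjoint, and we may take their indices $i,j$ to be independent of $n$. An edge between these two subtrees is a seam $F_n$ that separates $x^i_n$ from $x^j_n$ and misses both balls. Its limit $F$ has $x^i$ and $x^j$ on opposite sides, and contains neither. This is a contradiction.

Since $S$ is not separable, it contains a bounded infinite $\varepsilon$-separated set for some $\varepsilon>0$. A sufficiently large finite subset $A$ of this set does not embed isometrically in the Euclidean plane. By $(*)$, exactly one block contains $A$. For every $y\in S$ the set $A\cup\{y\}$ lies in a block, which must be that one. ∎

Call $Y\subset C$ *full* if it contains at least one block, and contains every block that it meets in more than one point. The main example is $Y=C$. Other full subsets are needed only in Section 7.

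**Proposition 4.3.** *Let $h:Y\to Y'$ be a homeomorphism between full subsets of two cones of $X$, and let $B\subset Y$ be a block. Then $h(B)$ is a block, and $h$ induces a bijection from the seams of $B$ to the seams of $h(B)$.*

*Proof.* By Lemma 4.2, $h(B)$ lies in a block $B'$. By fullness, $B'\subset Y'$. Likewise $h^{-1}(B')$ lies in a block. That block contains $B$, so it equals $B$ by $(*)$. Hence $h(B)=B'$.

A seam $F$ of $B$ has the form $B\cap B^*$ for another block $B^*$, and $B^*\subset Y$ by fullness. By $(*)$, the set $h(F)=B'\cap h(B^*)$ lies in a seam $F'$ of $B'$. In the same way $h^{-1}(F')$ lies in a seam $F''$ of $B$. Both $F\subset F''$ are Euclidean planes, so $F=F''$ and $h(F)=F'$. ∎

We also need the following special case of the topological splitting theorems of Kleiner–Leeb [KL] and Kapovich–Kleiner–Leeb [KKL].

**Splitting Theorem.** *Let $T_1,T_2,T_1',T_2'$ be asymptotic cones of regular trees of finite valence at least three. Every homeomorphism $T_1\times T_2\to T_1'\times T_2'$ is a product of homeomorphisms of the factors, after possibly interchanging $T_1'$ and $T_2'$.*

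## 5. Exotic rectangles

Fix a block $B=\lim_\omega B_n=T\times T'$ of type $p$. A *rectangle* in $B$ is a product $I\times J$ of nondegenerate compact segments of $T$ and $T'$. It is *exotic* if each of its four sides lies in a seam of $B$, but the rectangle itself lies in no seam of $B$.

By Proposition 4.3 and the Splitting Theorem, homeomorphisms between full subsets send exotic rectangles to exotic rectangles, and sides to sides.

**Proposition 5.1.**

1. *Every exotic rectangle in $B$ is a square whose side length belongs to $L_p(\omega)$.*
2. *Every horizontal segment that lies in a seam of $B$ and has length in $L_p(\omega)$ is a side of an exotic rectangle in $B$.*

To prove this, identify each $B_n$ with $\widetilde K_p$ as a covering of $K_p$. A seam of $B$ then has a sequence of labels, considered up to almost sure equality.

Call a sequence $(f_n)$ in $\mathbb F_p(t)$ *small* if $\deg f_n=o(n)$. By (2.2) and (2.3), if vertices $g_n,g'_n\in B_n$ represent the same point of $B$, then
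$$\frac{\mu(g_n')}{\mu(g_n)}\quad\text{and}\quad\frac{\lambda(g'_n)-\lambda(g_n)}{\mu(g_n)}\quad\text{are small.}\tag{5.1}$$
We often omit the index $n$ below.

**Lemma 5.2.** *Suppose a horizontal side of a rectangle $R$ lies in a seam $F$ of $B$, and a vertical side lies in a seam $F'$ of $B$. Then $R$ lies in a seam of $B$ if and only if $\lambda(F)=\lambda(F')$.*

*Proof.* Write $F_n=\ell_n\times m_n$ and $F'_n=\ell'_n\times m'_n$. If the labels agree, then $\ell_n\times m'_n$ is a seam by Lemma 2.1, and its limit contains $R$.

For the converse, it suffices to show that two seams of $B$ sharing two distinct points have the same label. Represent these points by vertices $g$ and $g'=ga_0^ib_0^j$ of the first seam. Then $|i|+|j|$ is not $o(n)$. Let $\Delta$ be the difference of the two labels. By (5.1), both $\Delta/\mu(g)$ and $\Delta/\mu(g')$ are small. If $\Delta\neq0$, their quotient $\xi^i\eta^j$ is small. This is impossible, since its degree is $|i|+|j|$. ∎

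*Proof of Proposition 5.1.* (1) Let $I\times J$ be exotic. Represent the endpoints of $I$ by sequences of tree vertices $x,x'$, and those of $J$ by $y,y'$. Put
$$g_1=(x,y),\quad g_2=(x',y),\quad g_3=(x',y'),\quad g_4=(x,y').$$
Along horizontal paths $\mu$ changes by powers of $\xi$, and along vertical paths by powers of $\eta$. These two functions are multiplicatively independent. So there are sequences of integers $m,k$ with
$$\mu(g_2)=\mu(g_1)\xi^m,\qquad\mu(g_3)=\mu(g_1)\xi^m\eta^k,\qquad\mu(g_4)=\mu(g_1)\eta^k.$$

The side from $g_1$ to $g_2$ lies in a seam. Its endpoints are therefore also represented by vertices $g$ and $ga_0^i$, where $\lim_\omega|i|/n=|I|$. By (5.1), $\xi^{m-i}$ is small. Hence $\lim_\omega|m|/n=|I|$. Similarly $\lim_\omega|k|/n=|J|$.

Choose a seam containing the side from $g_j$ to $g_{j+1}$, with indices modulo 4, and let $\lambda_j$ be its label. Put
$$A_j=(\lambda_j-\lambda_{j-1})/\mu(g_j).$$
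Each $A_j$ is small by (5.1), and nonzero by Lemma 5.2. The four differences of labels sum to zero, so
$$A_1+A_2\xi^m+A_3\xi^m\eta^k+A_4\eta^k=0.$$
Apply Lemma 3.1 with $U=\xi^{\pm1}$ and $V=\eta^{\pm1}$, choosing the signs of $m$ and $k$, and with $\delta=o(n)$. It gives powers $q_n$ of $p$ such that $|m|=q_n+o(n)$ and $|k|=q_n+o(n)$. Hence $|I|=|J|\in L_p(\omega)$.

(2) The endpoints of the segment, suitably ordered, are represented by vertices $g$ and $ga_0^q$, where $q=q_n$ is a power of $p$. Read from $g$, the relation of Lemma 2.2 bounds a $q\times(q+1)$ rectangle in $B_n$. Its bottom and top lie in seams. So do its left and right sides, apart from their first and last edges. All four sides of the limit rectangle therefore lie in seams of $B$.

The seams along the bottom and the left side have labels $\lambda(g)$ and $\lambda(gb_1)=\lambda(g)-\mu(g)$. These differ, so the rectangle is exotic by Lemma 5.2. ∎

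## 6. Proof of Theorem A

**Theorem 6.1.** *If a full subset of $\operatorname{Con}_\omega(X)$ is homeomorphic to a full subset of $\operatorname{Con}_{\omega'}(X)$, then $\theta(\omega)=\theta(\omega')$.*

*Proof.* Let $h:Y\to Y'$ be such a homeomorphism. By fullness, $Y$ contains blocks $B_3,B_5$ of types 3 and 5 with a common seam $F$. Choose a horizontal line in $F$. By Proposition 4.3 and the Splitting Theorem, its image is a horizontal or vertical line in the seam $h(F)$. In suitable arclength coordinates on these two lines, $h$ is an increasing homeomorphism $\varphi:\mathbb R\to\mathbb R$.

Fix $p\in\{3,5\}$, and let $p'$ be the type of $h(B_p)$. Let $s\in L_p(\omega)$ and $x\in\mathbb R$. By Proposition 5.1(2), the segment $[x,x+s]$ is a side of an exotic rectangle in $B_p$. Its image is a side of an exotic rectangle in $h(B_p)$. By Proposition 5.1(1),
$$\varphi(x+s)-\varphi(x)\in L_{p'}(\omega').$$
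The left side is continuous in $x$ and takes countably many values. It is therefore a constant $c(s)$.

Adding $p$ consecutive increments gives $c(ps)=p\,c(s)$. So there is $\kappa>0$ with $c(s)=\kappa s$ for all $s\in L_p(\omega)$. The additive group generated by $L_p(\omega)$ is dense in $\mathbb R$. Hence $\varphi(x)=\varphi(0)+\kappa x$ for all $x$. In particular, $\kappa$ is the same for both primes.

The inclusion $\kappa L_p(\omega)\subset L_{p'}(\omega')$ shows that $p$ is a power of $p'$. So $p'=p$, and the inclusion is an equality of cosets. Thus
$$L_3(\omega')=\kappa L_3(\omega),\qquad L_5(\omega')=\kappa L_5(\omega),$$
which gives $\theta(\omega')=\theta(\omega)$. ∎

It remains to show that $\theta$ is onto. Let $r>0$. Since $\log3/\log5$ is irrational, there are increasing sequences of positive integers $i_k,j_k$ with $5^{j_k}/3^{i_k}\to r$. Choose a nonprincipal ultrafilter $\omega$ containing $\{3^{i_k}:k\in\mathbb N\}$. Then $L_3(\omega)=3^{\mathbb Z}$ and $L_5(\omega)=r\,5^{\mathbb Z}$, so $\theta(\omega)$ is the class of $r$.

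The group $3^{\mathbb Z}5^{\mathbb Z}$ is countable, so there are $\mathfrak c$ classes. This proves Theorem A. ∎

## 7. Free products and the proof of Theorem B

A complete geodesic space is *tree-graded* with respect to a family of closed geodesic subsets, called *pieces*, if distinct pieces share at most one point and every simple geodesic triangle lies in a piece.

Let $H$ be $G*\Lambda$ or $G*\Lambda*\Sigma$. As a model for $H$, take the universal cover of the wedge of $K$, the locally symmetric manifold of $\Lambda$ and, in the second case, the Sol manifold of $\Sigma$. In the first case this model is CAT(0).

By [DS, Theorem 1.11], the cone $Z_\omega$ of this model is tree-graded. Its pieces are copies of the $\omega$-cones of $X$, of the symmetric space and, in the second case, of Sol. Every point lies in a piece of each kind.

Call a set with more than one point *robust* if it is path-connected and remains so after any one point is deleted. A union of robust sets that all contain two given points is robust. So every robust set lies in a unique maximal one, and distinct maximal robust sets share at most one point. Every robust subset of a tree-graded space lies in a piece [DS, §2].

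Blocks are robust by Lemma 4.1. Cones of the symmetric space are robust, because any two points lie in a flat plane. Cones of Sol are robust, because $\Sigma$ satisfies a law and is not virtually cyclic [DS, §6].

**Proposition 7.1.** *The spaces $Z_\omega$ fall into exactly $\mathfrak m$ homeomorphism classes.*

*Proof.* The upper bound was noted in the introduction.

For each $\omega$, choose a piece of $Z_\omega$ that is a copy of $\operatorname{Con}_\omega(X)$, and a block in it. Let $Y_\omega$ be the maximal robust subset of $Z_\omega$ containing this block. It lies in the chosen piece, and it is full there by maximality.

Fix $\omega'$, and suppose $h:Z_\omega\to Z_{\omega'}$ is a homeomorphism. The maximal robust set $h(Y_\omega)$ lies in a piece. If this piece is a copy of $\operatorname{Con}_{\omega'}(X)$, then $h(Y_\omega)$ is full in it, by Lemma 4.2 and maximality. Theorem 6.1 then gives $\theta(\omega)=\theta(\omega')$.

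Otherwise $h(Y_\omega)$ is a whole piece, so $Y_\omega$ is homeomorphic to $\operatorname{Con}_{\omega'}(\Lambda)$ or to $\operatorname{Con}_{\omega'}(\Sigma)$. By Theorem 6.1, each of these possibilities occurs for at most one value of $\theta(\omega)$. Thus $\theta$ takes at most three values on each homeomorphism class. Since $\theta$ is onto, there are at least $\mathfrak c$ classes.

Now suppose that CH fails. Each $Z_\omega$ has cardinality $\mathfrak c$, so it has at most $\mathfrak c$ maximal robust subsets. One of them is homeomorphic to $\operatorname{Con}_\omega(\Lambda)$. Each homeomorphism class of the $Z_\omega$ thus accounts for at most $\mathfrak c$ classes of cones of $\Lambda$. By [KSTT, Theorem 1.1] there are $2^{\mathfrak c}$ of the latter, so there are $2^{\mathfrak c}$ of the former. ∎

The case $H=G*\Lambda$ is Theorem B.

## 8. Fundamental groups and the proof of Theorem C

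Say that sets or loops $A_k$ *converge to a point* $z$ if each neighbourhood of $z$ contains all but finitely many of them. Dimension means covering dimension.

Call a tree-graded space *admissible* if:

* each piece is either CAT(0) or belongs to a specified family of one-dimensional pieces, called *wild*;
* for every point, some sequence of embedded circles, each lying in a wild piece, converges to that point.

Burillo [Bu] proved that the cones of Sol are one-dimensional and contain a Hawaiian earring. They are also homogeneous. So the cones $Z_\omega$ for $G*\Lambda*\Sigma$ are admissible, with the cones of Sol as wild pieces. Theorem C now follows from Proposition 7.1 and the next result.

**Theorem 8.1.** *Admissible spaces with isomorphic fundamental groups are homeomorphic.*

### Facts about one-dimensional spaces

Let $Y$ be a metrizable space of dimension at most one. A path is *reduced* if all its null-homotopic subloops are constant. We compare paths up to monotone reparametrization. Let $E$ be the Hawaiian earring, with loops $e_1,e_2,\dots$. We use the following known results; see [CC, E1] for (O1)–(O3), [EK] for (O4), and [E1] for (O5).

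* **(O1)** Every path $\gamma$ in $Y$ is homotopic rel endpoints to a unique reduced path. This path is obtained by making $\gamma$ constant on a family of disjoint intervals, on each of which $\gamma$ is a loop.
* **(O2)** Composable reduced paths can be written as $\gamma w$ and $w^{-1}\gamma'$ with $\gamma\gamma'$ reduced. An essential reduced loop has the form $ucu^{-1}$, where $c$ is a nonconstant loop all of whose powers are reduced.
* **(O3)** Every null-homotopic loop $S^1\to Y$ factors through a dendrite.
* **(O4)** The group $\pi_1Y$ is residually free.
* **(O5)** Every homomorphism $\pi_1E\to\pi_1Y$ has the form $[\gamma]\mapsto[w\,(f\circ\gamma)\,w^{-1}]$, for a continuous map $f:E\to Y$ and a path $w$.

Applied to a bouquet of circles, (O5) gives Higman's theorem that a homomorphism from $\pi_1E$ to a free group kills all but finitely many $e_k$.

### Projections to wild pieces

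Let $Z$ be admissible. By [DS, §2], each piece $W$ contains every geodesic between two of its points. The nearest-point projection $r_W:Z\to W$ is a continuous retraction that is locally constant outside $W$. It follows that
$$A\text{ connected and }r_W|_A\text{ nonconstant}\quad\Longrightarrow\quad r_W(A)\subset A.\tag{8.1}$$
Indeed, if $w\in r_W(A)\setminus A$, then $A\cap r_W^{-1}(w)$ is nonempty, open and closed in $A$.

Write $x\sim y$ if $r_W(x)=r_W(y)$ for all wild $W$. Call the equivalence classes *tame*.

**Lemma 8.2.** *Every tame class is convex and CAT(0). If $x\sim y$ and $x'\sim y'$ but $x\not\sim x'$, then*
$$d(x,y)\le d(x,x')+d(y,y').\tag{8.2}$$

*Proof.* Suppose a geodesic meets a piece $W$ in a nondegenerate segment. Then the endpoints of the geodesic project to the two ends of that segment. So a geodesic between equivalent points meets each wild $W$ in at most one point. By (8.1), $r_W$ is constant on it. This proves convexity.

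A nondegenerate simple geodesic bigon or triangle in a tame class lies in a piece. That piece is not wild, so it is CAT(0). Hence geodesics in the class are unique. Moreover, every geodesic triangle in the class is a tripod, or a triangle in a CAT(0) piece with three segments attached. Such triangles satisfy the CAT(0) inequality.

For (8.2), choose a wild $W$ with $r_W(x)\neq r_W(x')$. By (8.1), geodesics $[x,x']$ and $[y,y']$ both contain the point $r_W(x)=r_W(y)$. ∎

Let $\mathcal W$ be a countable set of wild pieces. A path $\alpha$ is *supported on* $\mathcal W$ if $r_W\alpha$ is constant for every wild $W\notin\mathcal W$.

Every path is supported on some such set. To see this, fix a geodesic $[\alpha(s),\alpha(t)]$ for each pair of rationals $s,t$. If $r_W\alpha$ is nonconstant, then $W$ meets one of these geodesics in a nondegenerate segment. Only countably many pieces can do so.

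Define
$$q=(r_W)_{W\in\mathcal W}:Z\longrightarrow\prod_{W\in\mathcal W}W,\qquad Y=q(Z).$$
The space $Y$ is metrizable, and $\dim Y\le1$. Indeed, suppose first that $\mathcal W$ is finite and nonempty. If $W\in\mathcal W$ is a piece nearest to $z$, then $q(z)=q(r_W(z))$. So $Y$ is the finite union of the closed sets $q(W)\cong W$. In general, $Y$ embeds in an inverse limit of a sequence of such spaces. The bound follows from the sum, inverse limit and subspace theorems for metrizable spaces [En].

Let $N$ be the intersection of the kernels of all homomorphisms from $\pi_1Z$ to free groups. Put $\Pi=\pi_1Z/N$. This quotient depends only on the abstract group $\pi_1Z$. Every loop in $Z$ determines a conjugacy class in $\Pi$. By (O4), $q_*$ factors through $\Pi$.

**Lemma 8.3.** *If a loop $\alpha$ is supported on $\mathcal W$ and $q\alpha$ is null-homotopic, then $\alpha$ is trivial in $\Pi$.*

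*Proof.* Let $\psi$ be a homomorphism from $\pi_1Z$ to a free group. By Higman's theorem, each point of $Z$ has a neighbourhood all of whose loops are killed by $\psi$. So $\ker\psi$ corresponds to a regular covering $\widetilde Z\to Z$. We must show that $\alpha:S^1\to Z$ lifts.

By (O3), $q\alpha$ factors through a surjection $\tau:S^1\to\Delta$ onto a dendrite. For $v\in\Delta$, the compact set $A_v=\alpha(\tau^{-1}v)$ lies in one tame class $D_v$. The covering is trivial over $D_v$, by Lemma 8.2.

Let $O\subset\Delta$ be open. Call a continuous lift of $\alpha|_{\tau^{-1}O}$ *coherent* if, for each $v\in O$, it is given on $\tau^{-1}v$ by a single continuous section over $D_v$. Since $\tau$ is a quotient map, two coherent lifts differ by a locally constant function from $O$ to the deck group.

We show that coherent lifts exist near each $v$. Fix a section $\sigma$ over $D_v$. Choose $\varepsilon>0$ so that $\psi$ kills all loops in each ball of radius $10\varepsilon$ centred in $A_v$. Choose a neighbourhood $O$ of $v$ such that $\alpha(\tau^{-1}O)$ lies in the open $\varepsilon$-neighbourhood of $A_v$.

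For $t\in\tau^{-1}O$, choose $a\in A_v$ with $d(a,\alpha(t))<\varepsilon$, and lift a geodesic $[a,\alpha(t)]$ starting at $\sigma(a)$. By convexity of $D_v$ and the choice of $\varepsilon$, the endpoint is independent of the choices and is continuous in $t$.

Let $v'\in O$. If $D_{v'}=D_v$, this lift is given on $\tau^{-1}v'$ by $\sigma$. Otherwise, take $x',y'\in A_{v'}$ and points $x,y\in A_v$ within $\varepsilon$ of them. By (8.2) and symmetry, $d(x,y)$ and $d(x',y')$ are at most $2\varepsilon$. The geodesic quadrilateral $x,x',y',y$ therefore lifts to a closed one. Since $[x',y']\subset D_{v'}$, the chosen lifts of $x'$ and $y'$ lie in the same section over $D_{v'}$. So the lift is coherent.

The coherent lifts are thus the local sections of a covering space of $\Delta$. A dendrite is simply connected and locally path-connected, so there is a global section. It is a lift of $\alpha$. ∎

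### Cores of loops

Let $\alpha$ be a loop that is supported on $\mathcal W$ and nontrivial in $\Pi$. By Lemma 8.3 and (O2), the reduced form of $q\alpha$ is $ucu^{-1}$ with $c$ nonconstant. Each coordinate of $c$ is a loop in a wild piece of $Z$.

Define the *core* $K(\alpha)\subset Z$ to be the union of the images of the nonconstant coordinates of $c$. It is nonempty. By (8.1), for every path $\gamma$ in $Z$,
$$\operatorname{im}(q\gamma)\supset\operatorname{im}(c)\quad\Longrightarrow\quad\operatorname{im}(\gamma)\supset K(\alpha).\tag{8.3}$$

**Lemma 8.4.**

1. *Every loop conjugate to $\alpha$ in $\Pi$ contains $K(\alpha)$. In particular, any two loops in the same nontrivial conjugacy class of $\Pi$ intersect.*
2. *Some loop conjugate to $\alpha$ in $\Pi$ lies within distance $\operatorname{diam}K(\alpha)$ of $K(\alpha)$.*

*Proof.* (1) If $\gamma$ is such a loop, there is a path $w$ with $(q\gamma)^m\simeq wc^mw^{-1}$ for all $m$. By (O2), for large $m$ the reduced form contains a copy of $c$. By (O1), the image of $q\gamma$ contains that of $c$. Now apply (8.3).

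(2) Parametrize the reduced form of $q\alpha$ as in (O1). On each maximal interval where it is constant, replace $\alpha$ by a geodesic with the same endpoints. These geodesics lie in tame classes. We obtain a continuous loop $\alpha'$, supported on $\mathcal W$, with $q\alpha'=ucu^{-1}$.

Write $\alpha'=\alpha_1\alpha_2\alpha_3$ accordingly, choosing $\alpha_2$ so that $q\alpha_2$ is not constant near either end. The endpoints of $\alpha_2$ are equivalent. Close it by a geodesic to get a loop $\beta$. By Lemma 8.3, $\alpha_1\beta\alpha_1^{-1}$ equals $\alpha$ in $\Pi$.

If $q\alpha_2$ is nonconstant on an interval, then by (8.1) the path $\alpha_2$ meets $K(\alpha)$ on that interval. So each point of $\beta$ lies in the closure of $K(\alpha)$, or on a geodesic with endpoints in that closure. ∎

**Lemma 8.5.** *Let $h:\pi_1E\to\Pi$ be a homomorphism with $h(e_k)\neq1$ for all $k$. Then there are loops in the conjugacy classes of the $h(e_k)$ that converge to a point of $Z$.*

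*Proof.* Represent $h(e_k)$ by a based loop $\alpha_k$, and choose one $\mathcal W$ supporting all of them. Let $u_kc_ku_k^{-1}$ be the reduced form of $q\alpha_k$, and put $K_k=K(\alpha_k)$. By Lemma 8.4(2), it suffices to show that the $K_k$ converge to a point.

Suppose they do not. Since $Z$ is complete, the diameters of the sets $\bigcup_{j\ge k}K_j$ are bounded away from zero. Apply (O5) to $q_*h$, obtaining $f$ and $w$, and fix a metric on $Y$. After passing to a subsequence and renumbering, there is $\varepsilon>0$ such that, for all $k$,
$$\operatorname{diam}(K_k\cup K_{k+1})\ge\varepsilon,\qquad \operatorname{diam}f\Big(\bigcup_{j>k}e_j\Big)<\operatorname{diam}c_k.\tag{8.4}$$

For a path $\gamma$ in $Y$, let $\nu_k(\gamma)$ be the largest number of nonoverlapping subpaths of diameter at least $\operatorname{diam}c_k$. This number is finite and does not increase under reduction. Also $\nu_k(\gamma\gamma')\le\nu_k(\gamma)+\nu_k(\gamma')+1$.

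Consider the infinite concatenation $g=e_1^{2m_1}e_2^{2m_2}\cdots\in\pi_1E$, with positive integers $m_k$ to be chosen. Let $\alpha$ represent $h(g)$. For every $k$ we have $q\alpha\simeq P_k\,c_k^{2m_k}\,S_k$, where
$$P_k=(q\alpha_1)^{2m_1}\cdots(q\alpha_{k-1})^{2m_{k-1}}u_k,\qquad S_k=u_k^{-1}\,w\,f\big(e_{k+1}^{2m_{k+1}}e_{k+2}^{2m_{k+2}}\cdots\big)\,w^{-1}.$$
By (8.4), both $\nu_k(P_k)$ and $\nu_k(S_k)$ are bounded by an integer $M_k$ that does not depend on $m_k,m_{k+1},\dots$.

Let $Q_k$ be the reduced form of $P_kc_k^{m_k}$, and let $Q_0$ be constant. Choose the exponents recursively so that
$$m_k\ge M_k+\nu_k(Q_{k-1})+3.$$
By (O2), reduction of $P_kc_k^{2m_k}S_k$ affects at most $M_k+1$ copies of $c_k$ at each end of the middle factor. So $Q_k$ is an initial segment of the reduced form of $q\alpha$, and it ends with at least $\nu_k(Q_{k-1})+2$ copies of $c_k$. The last of these copies must begin after the end of $Q_{k-1}$.

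The reduced form of $q\alpha$ therefore contains nonoverlapping copies of $c_1,c_2,\dots$ in that order. By (O1) and (8.3), $\alpha$ has nonoverlapping subpaths containing $K_1,K_2,\dots$ in that order. Their parameter intervals converge to a point. By continuity of $\alpha$, so do the sets $K_k$. This contradicts (8.4). ∎

### Proof of Theorem 8.1

An isomorphism $\pi_1Z\to\pi_1Z'$ induces an isomorphism $\Phi:\Pi\to\Pi'$.

A one-dimensional metric space retracts onto each embedded circle in it. So every embedded circle in a wild piece is a retract of $Z$, and is nontrivial in $\Pi$. Hence for each $z\in Z$ there are loops $\gamma_k$, nontrivial in $\Pi$, that converge to $z$.

Join these loops to $z$ by geodesics. This defines a continuous map $E\to Z$, and hence a homomorphism $\pi_1E\to\Pi\to\Pi'$. By Lemma 8.5, there are loops $\gamma'_k$ in the conjugacy classes $\Phi[\gamma_k]$ that converge to a point $z'\in Z'$.

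By Lemma 8.4(1), $z'$ does not depend on the choice of the $\gamma_k'$. Interleaving two sequences shows that it does not depend on the choice of the $\gamma_k$ either. Put $\phi(z)=z'$. The same construction for $\Phi^{-1}$ sends $z'$ to $z$, as we see by starting with the loops $\gamma'_k$. By symmetry, $\phi$ is a bijection.

Finally, let $z_k\to z$. By the definition of $\phi(z_k)$, there is a loop $\gamma_k$ within $1/k$ of $z_k$, nontrivial in $\Pi$, such that $\Phi[\gamma_k]$ contains a loop $\beta_k$ within $1/k$ of $\phi(z_k)$. The $\gamma_k$ converge to $z$. So the classes $\Phi[\gamma_k]$ also contain loops converging to $\phi(z)$. These loops meet the $\beta_k$, by Lemma 8.4(1). Hence $\phi(z_k)\to\phi(z)$.

Thus $\phi$ is continuous, and by symmetry so is its inverse. This proves Theorem 8.1, and with it Theorem C. ∎
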